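\documentclass[12pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\OOO}{{\mathcal O}}
\newcommand{\tY}{\widetilde Y}
\newcommand{\tX}{\widetilde X}
\newcommand{\Tors}{\operatorname{Tors}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\pr}{\operatorname{pr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Cubic fivefolds and sextic double solids]{The intermediate Jacobian of the cubic fivefold and nodal sextic double solids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A general plane in a general cubic fivefold $X$ defines a double solid branched in a sextic with 31 nodes. We prove that this is a factorial Fano threefold whose principally polarized intermediate Jacobian is $J(X)$, and that the very general fiber of the period map of these threefolds is an open part of the surface of planes of $X$. The members of a fiber have the same integral Hodge structure, but they are pairwise non-birational, and two very general ones are not even stably birational. We also prove that for a very general $X$, no family of surfaces parametrizes $J(X)$ with rationally connected fibers or with odd degree.
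\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

Two questions have guided the study of intermediate Jacobians since the work of Clemens and Griffiths \cite{CG}. Can $J(X)$ be parametrized by cycles on $X$ as efficiently as the Jacobian of a curve is parametrized by divisors? And how much of $X$ does it remember?

For the cubic threefold both answers are as good as possible. The elliptic quintics dominate $J(X)$ with fibers birational to $\PP^5$ \cite{MT-1}, \cite{IM}, and $J(X)$ determines $X$. For the quartic double solid, Abel--Jacobi maps were studied by Welters \cite{We}, by Clemens \cite{C}, and by Markushevich and Tikhomirov \cite{MT-2}, who approached the elliptic quintics through a degeneration of the double solid. The geometry of the theta divisor led to its irrationality \cite{V-1} and to the Torelli theorem \cite{De}.

Voisin \cite{V-2} asked in general for Abel--Jacobi maps with rationally connected fibers, and showed in \cite{V-3} that there are none for a very general quartic double solid with seven nodes. As to the second question, the period map of Fano threefolds may have fibers of positive dimension. For quartic double solids with many nodes this is forced by the small dimension of $J(X)$. For Fano threefolds of degree 10 it has a geometric reason: the surfaces found in the fibers in \cite{DIM} consist of birational threefolds. One might thus hope that a large intermediate Jacobian determines the birational class of a Fano threefold of Picard number one, or at least its stable birational class, up to countably many choices. The stable class is known to vary in several classical families \cite{V-4}, but there the periods vary as well.

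In this paper we give negative answers to both questions, for one and the same family of abelian varieties: the 21-dimensional intermediate Jacobians of cubic fivefolds. Let $X\subset\PP^6$ be a general cubic and $\Pi\subset X$ a general plane. The projection from $\Pi$ is a fibration in quadric surfaces over $\PP^3$, whose discriminant is a sextic with 31 nodes. Let $Y_\Pi$ be the double solid branched in this sextic and $\tY_\Pi$ the blow-up of its nodes.

Our first result is that $Y_\Pi$ is a factorial Fano threefold of Picard number one, and that $J(\tY_\Pi)\simeq J(X)$ as principally polarized abelian varieties (Theorem \ref{iso}). These double solids have 37 moduli. The very general fiber of their period map is an open part of the surface of planes of $X$, and no two of its members are birational (Theorem \ref{fibers}). The main result is that two very general members of a fiber are not stably birational. More precisely, every algebraic correspondence between them acts on the intermediate Jacobians by a map divisible by 2 and kills the Brauer group (Theorem \ref{stable}). Finally, if $X$ is very general and a family of 2-cycles on $X$ has a dominant Abel--Jacobi map, then the general fiber of this map is not rationally connected, and if it is finite, its cardinality is even (Theorem \ref{param}). So the parametrization of \cite{MT-1}, \cite{IM} has no analogue for cubic fivefolds.

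The last two theorems rest on one observation: an algebraic correspondence sends a vanishing cycle to an \emph{integral} combination of vanishing cycles. Hodge theory predicts this only with rational coefficients. The group $H^3(\tY_\Pi,\ZZ)$ is an extension of $H^5(X,\ZZ)$ by $\ZZ/2$. When $\Pi$ moves in $X$, the periods stay constant, but the monodromy exchanges the two liftings of a vanishing cycle of $X$. A correspondence which exists for all $\Pi$ has to be compatible with both liftings, and this makes it even. For Theorem \ref{param}, we construct a cubic fivefold with 26 nodes whose vanishing cycles span a non-primitive sublattice.

Several of the tools are classical. Sextics with 31 nodes of this kind are well known, see \cite{CC}. The Brauer class of the family of rulings comes from Artin and Mumford \cite{AM}, and the torsion of double solids is studied in \cite{En}. With rational coefficients, Theorem \ref{iso} is what the theory of quadric fibrations leads one to expect, compare \cite{B-1}, \cite{K}; what we need is its integral form. Our specialization arguments are topological variants of those of \cite{V-3}, and of the argument of Gabber and Colliot-Th\'el\`ene \cite{CT} used in \cite{BO}.

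We do not decide whether the cubic fivefold is rational. Theorem \ref{iso} shows that its polarized intermediate Jacobian alone cannot prove it irrational (Corollary \ref{rational}).

The paper is arranged as follows. In Section 1 we compute the cohomology of $\tY_\Pi$ and construct the isomorphism of intermediate Jacobians. In Section 2 we recover the pair $(X,\Pi)$ from the double solid and describe the fibers of the period map. Section 3 treats the monodromy along these fibers and the stable birational types. Section 4, which is independent of the others, is devoted to parametrizations of $J(X)$.

\section{The double solid of a plane in a cubic fivefold}

\subsection{Notation}
We work over $\CC$. Homology and cohomology have integer coefficients unless stated otherwise. On smooth projective varieties we identify them by Poincar\'e duality, and $(\ ,\ )$ is the intersection form.

\begin{itemize}
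\item $X\subset\PP^6$, a smooth cubic, and $h$, its hyperplane class.
\item $V=H^5(X)$, a unimodular symplectic lattice of rank 42.
\item $\Pi\subset X$, a plane, $\tX$, the blow-up of $X$ along $\Pi$, and $g:\tX\to\PP^3$, the projection from $\Pi$.
\item $S(X)$, the scheme of planes in $X$.
\item $\tau:H_1(S(X))\to H_5(X)=V$, the cylinder homomorphism. It sends a loop to the cycle swept out by its planes.
\end{itemize}

We will use the following result of Collino \cite{Co}.

\begin{proposition}\label{Collino}
For $X$ general, $S(X)$ is a smooth irreducible surface, and the Abel--Jacobi map induces an isomorphism $\operatorname{Alb}S(X)\simeq J(X)$. In particular, $\tau$ is surjective.
\end{proposition}

\subsection{The quadric fibration}
Choose coordinates $x_0,x_1,x_2,y_0,\dots,y_3$ in which $\Pi=\{y=0\}$. The equation of $X$ is
$$
\sum a_{ij}(y)x_ix_j+2\sum b_i(y)x_i+c(y)=0,
$$
where $a_{ij}=a_{ji}$, $b_i$, $c$ have degrees $1,2,3$. Put $E=\OOO_{\PP^3}^{\oplus3}\oplus\OOO_{\PP^3}(-1)$. Then $\tX\subset\PP(E)$ is the family of quadric surfaces given by the symmetric map
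$$
M=\begin{pmatrix}a&b\\ b^t&c\end{pmatrix}:E(-1)\longrightarrow E^\vee .
$$
We call the pair $(X,\Pi)$ \emph{good} if $X$ is smooth and the section $M$ of $(\operatorname{Sym}^2E^\vee)(1)$ is transversal to the loci of forms of constant rank. This bundle is globally generated, so a general pair is good. We denote by $U(X)\subset S(X)$ the open set of planes that form a good pair with $X$. It is dense for general $X$.

Let $(X,\Pi)$ be good. Then $M$ has rank $\ge2$ everywhere, and rank 2 on a finite set $\Sigma$. The sextic $W=\{\det M=0\}$ has nodes at $\Sigma$ and is smooth elsewhere. By \cite{HT}, the cardinality of $\Sigma$ is $4(e_1e_2-e_3)$, where the $e_i$ are the elementary symmetric functions of $\frac12,\frac12,\frac12,\frac32$. This gives $4(9-\frac54)=31$.

Let $\pi:Y=Y_\Pi\to\PP^3$ be the double cover branched in $W$. It is a Fano threefold with 31 nodes, and $\pi$ is its anticanonical map. Let $Y^\circ$ be its smooth locus and $\tY$ the blow-up of the nodes. The threefold $\tY$ is rationally connected, and $\tY\smallsetminus Y^\circ$ is a disjoint union of 31 smooth quadric surfaces.

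Let $F\subset G(2,E)$ be the variety of lines in the fibers of $g$. By transversality, it is a smooth fourfold. The Stein factorization of $F\to\PP^3$ is a map $p:F\to Y$. Its restriction $F^\circ\to Y^\circ$ is a smooth conic bundle, whose fibers are the rulings of the quadrics, and its fiber over a node is a union of two planes (see \cite{K}). We denote by $\beta\in H^3(Y^\circ)$ the Euler class of the $S^2$-bundle $F^\circ\to Y^\circ$. It satisfies $2\beta=0$.

\begin{lemma}\label{cohom}
For a good pair the following assertions hold:

(i) $H^3(\tY)$ is a subgroup of $H^3(Y^\circ)$ with torsion free quotient. The torsion subgroup of both is $\ZZ/2$, generated by $\beta$.

(ii) $Y$ is factorial of Picard number one, and $b_3(\tY)=42$.
\end{lemma}

\begin{proof}
The first statement of (i) follows from the Gysin sequence of the exceptional quadrics, which also gives $H^1(Y^\circ)=0$ and $b_2(\tY)=b_2(Y^\circ)+31$.

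Put $P^\circ=\PP^3\smallsetminus\Sigma$ and $X^\circ=g^{-1}(P^\circ)$. The complement of $X^\circ$ in $\tX$ is a union of 62 planes. Hence $H^4(X^\circ)=H^4(\tX)$, and there is an exact sequence
$$
0\to V\to H^5(X^\circ)\to\ZZ^{62}.
$$
The group $H^4(\tX)$ has rank 3 and is generated by classes restricted from $\PP(E)$. So its image in $H^4(Q)=\ZZ$, for a smooth fiber $Q$ of $g$, is $2\ZZ$.

The nonzero cohomology groups of $P^\circ$ are $\ZZ$ in degrees $0,2,4$, and $H^5(P^\circ)=\ker(\ZZ^{31}\to\ZZ)$. The composition $H^5(P^\circ)\to H^5(X^\circ)\to\ZZ^{62}$ is induced by the diagonal embedding of $\ZZ^{31}$, so it is injective with primitive image. Therefore $g^*$ is injective on $H^5(P^\circ)$, and $H^5(X^\circ)/g^*H^5(P^\circ)$ is torsion free.

Consider the Leray spectral sequence of $X^\circ\to P^\circ$. The fibers are smooth quadrics or cones over a smooth conic. Thus the nonzero direct images of $\ZZ$ are
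$$
R^0=\ZZ,\qquad R^2=\pi_*\ZZ,\qquad R^4=\ZZ,
$$
where the middle isomorphism takes the degree on the lines of each ruling. We have seen that no differential hits $E^{5,0}$ and that $E_\infty^{0,4}=2\ZZ$. Counting ranks in degree 4, we get $b_2(Y^\circ)=1$. The image of $d_3:E^{0,4}\to E^{3,2}=H^3(Y^\circ)$ has order 2. Since $E^{1,4}=E^{6,0}=0$, its cokernel is $H^5(X^\circ)/g^*H^5(P^\circ)$. Hence $\Tors H^3(Y^\circ)=\ZZ/2$.

Let us check that $\beta\ne0$. The exceptional quadrics are simply connected, so $\Br Y^\circ=\Br\tY=\Tors H^3(\tY)$, and $\beta$ is the Brauer class of the conic bundle. If it vanished, the generic fiber of $g$ would contain a line defined over $\CC(Y)$, whose conjugate lies in the other ruling. Their intersection point would be a rational section of $g$. Its class in $H^4(\tX)$ would have degree 1 on $Q$, which is impossible. This proves (i).

As $b_2(Y^\circ)=1$, the class group of $Y$ has rank one. The local class group of a threefold node has no torsion, so $Y$ is factorial. A smooth sextic double solid has Euler characteristic $-100$, and each blown-up node adds 4. Thus $24=2+2\cdot32-b_3(\tY)$, and $b_3(\tY)=42$.
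\end{proof}

\subsection{The Abel--Jacobi isomorphism}
We write $H=H^3(\tY)$ and $\overline H=H/\ZZ\beta$. Let
$$
F\xleftarrow{\ r\ }L\xrightarrow{\ q\ }X
$$
be the universal line. The map $q$ is generically finite of degree 2. For $\alpha\in V$, put $z(\alpha)=r_*q^*\alpha\in H^3(F)$. Since $H^1(Y^\circ)=0$, the Gysin sequence of the conic bundle gives an isomorphism $p^*:H^3(Y^\circ)/\ZZ\beta\to H^3(F^\circ)$. Define $\phi(\alpha)$ by
\begin{equation}\label{phi}
p^*\phi(\alpha)=z(\alpha)|_{F^\circ}.
\end{equation}

\begin{theorem}\label{iso}
For every good pair, $\phi$ is an isomorphism of integral Hodge structures $V(1)\to\overline H$, and $(\phi(\alpha),\phi(\alpha'))=-(\alpha,\alpha')$. Hence $J(\tY)\simeq J(X)$ as principally polarized abelian varieties.
\end{theorem}

\begin{proof}
With rational coefficients, $p^*$ is an isomorphism of mixed Hodge structures. So $\phi(\alpha)$ lies in the lowest weight part of $H^3(Y^\circ,\QQ)$, which is $H^3(\tY,\QQ)$. By Lemma \ref{cohom} (i), $\phi$ is a morphism of Hodge structures $V(1)\to\overline H$.

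Let $\sigma\in H^2(F)$ be the Pl\"ucker class. On $L$ we have $h^2=\sigma h-\sigma'$ for some $\sigma'\in H^4(F)$. Write $q^*\alpha=h\,z(\alpha)+w$ with $w\in H^5(F)$. The class $h\alpha\in H^7(X)$ is zero, whence $w=-\sigma z(\alpha)$ and $q^*\alpha=(h-\sigma)z(\alpha)$. As $r_*(h-\sigma)^2=-\sigma$, we obtain
\begin{equation}\label{form}
2(\alpha,\alpha')=-\int_F\sigma\,z(\alpha)z(\alpha').
\end{equation}
This is the computation made for cubic fourfolds in \cite{BD}.

The map $H^3(Y,\QQ)\to H^3(\tY,\QQ)$ is surjective, because quadric surfaces have no odd cohomology. Let $u,u'\in H^3(Y,\QQ)$ lift $\phi(\alpha),\phi(\alpha')$. The complement of $F^\circ$ has codimension 2, so $H^3(F)\to H^3(F^\circ)$ is injective, and (\ref{phi}) gives $z(\alpha)=p^*u$, $z(\alpha')=p^*u'$. The class $\sigma$ has degree 2 on the conics. Hence the right hand side of (\ref{form}) equals $-2(\phi(\alpha),\phi(\alpha'))$.

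Thus $\phi$ embeds the unimodular lattice $V$, with its form reversed, in the lattice $\overline H$, which has the same rank by Lemma \ref{cohom} (ii). So $\phi$ is bijective. On each side the principal polarization is the intersection form, taken with the sign that makes it positive. Therefore $\phi$ respects the polarizations.
\end{proof}

\begin{corollary}\label{rational}
For a general cubic fivefold $X$, there is a smooth projective rational fivefold whose principally polarized intermediate Jacobian is $J(X)$.
\end{corollary}

\begin{proof}
The double solid $Y$ is a divisor in $\PP(\OOO_{\PP^3}\oplus\OOO_{\PP^3}(3))$. Blowing up the 31 nodes, we embed $\tY$ in a smooth rational fourfold $R$ without odd cohomology. The blow-up of $R\times\PP^1$ along $\tY\times\{0\}$ has $H^5=H^3(\tY)(-1)$.
\end{proof}

\section{The fibers of the period map}

\subsection{Recovering the cubic and the plane}
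We use the dictionary between symmetric matrices and self-dual sheaves, for which see \cite{B-3}.

\begin{proposition}\label{recover}
Two good pairs with isomorphic double solids are projectively equivalent.
\end{proposition}

\begin{proof}
Since $\pi$ is the anticanonical map, we may assume that the two matrices $M,M'$ define the same sextic $W$. The cokernel $\mathcal C$ of $M$ is a reflexive sheaf of rank one on $W$. It is invertible off $\Sigma$, and at every node it is the nonzero element of the analytic local class group $\ZZ/2$. The symmetry of $M$ gives
$$
\mathcal Hom_W(\mathcal C,\OOO_W(6))\simeq\mathcal Ext^1_{\PP^3}(\mathcal C,\OOO_{\PP^3})\simeq\mathcal C(1),
$$
so the reflexive square of $\mathcal C$ is $\OOO_W(5)$. The same is true for the cokernel $\mathcal C'$ of $M'$. Hence $\mathcal C$ and $\mathcal C'$ differ by an invertible sheaf with trivial square. A surface in $\PP^3$ is simply connected, so $\mathcal C\simeq\mathcal C'$.

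We have $\operatorname{Ext}^1(E^\vee,E(-1))=\Hom(E^\vee,E(-1))=0$. So every homomorphism between such cokernels lifts uniquely to $E^\vee$. We obtain automorphisms $A$ of $E^\vee$ and $B$ of $E$ with $AM=M'B$. Transposing, we get $MA^t=B^tM'$, whence
$$
(B^tA)M=B^tM'B=M(A^tB).
$$
Thus $B^tA$ induces an automorphism of $\mathcal C$, which is a scalar $\lambda$. By the uniqueness of the lifting, $B^tA=\lambda$, and $B^tM'B=\lambda M$. Finally, every automorphism of $E$ is induced by a linear change of coordinates in $\PP^6$ which preserves $\Pi$ and multiplies $y$ by a scalar.
\end{proof}

\subsection{The Torelli problem}
We need three known results.

\begin{itemize}
\item A $\QQ$-factorial double solid branched in a nodal sextic is birationally superrigid \cite{CP}. In particular, a birational map between two of them is an isomorphism.
\item A smooth cubic fivefold with the same polarized Hodge structure as a very general one is isomorphic to it. This is a case of the generic Torelli theorem \cite{Do}.
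\item A general cubic fivefold has no nontrivial automorphism \cite{MM}.
\end{itemize}

\begin{theorem}\label{fibers}
(i) The double solids of good pairs depend on $37$ moduli. Their branch surfaces are dense in a component of the variety of $31$-nodal sextics.

(ii) For $X$ general, the threefolds $Y_\Pi$, $\Pi\in U(X)$, are pairwise non-birational.

(iii) For $X$ very general, $J(X)$ is simple, and the double solids of good pairs with intermediate Jacobian $J(X)$ are exactly the $Y_\Pi$, $\Pi\in U(X)$.
\end{theorem}

\begin{proof}
The pairs depend on $35+2$ moduli, and so do the double solids, by Proposition \ref{recover}. The factoriality of $Y$ means that $\Sigma$ imposes independent conditions on quintics \cite{C}, hence also on sextics. So the variety of 31-nodal sextics is smooth at $W$, with $68-31=37$ moduli. This proves (i).

If $Y_\Pi$ and $Y_{\Pi'}$ are birational, they are isomorphic by Lemma \ref{cohom} (ii) and superrigidity. By Proposition \ref{recover}, an automorphism of $X$ sends $\Pi$ to $\Pi'$, so $\Pi=\Pi'$.

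The monodromy group of cubic fivefolds has finite index in $\operatorname{Sp}(V)$ \cite{B-2}, which gives the simplicity. The rest of (iii) follows from Theorem \ref{iso} and the generic Torelli theorem.
\end{proof}

\section{Vanishing cycles and algebraic correspondences}

\subsection{Notation}
\begin{itemize}
\item $\mathcal P$, the variety of good pairs $(X,\Pi)$ for which $S(X)$ is a smooth irreducible surface.
\item $\mathcal Q$, the variety of triples $(X,\Pi,\Pi')$ with $(X,\Pi),(X,\Pi')\in\mathcal P$. It contains $\mathcal P$ as the diagonal.
\item $\bar x=\phi^{-1}(x \bmod\beta)\in V$, for $x\in H$.
\item $T_v$, for $v\in V$, the automorphism $x\mapsto x+(\bar x,v)\beta$ of $H$.
\end{itemize}
Both $\mathcal P$ and $\mathcal Q$ are smooth and irreducible. The $\tY_\Pi$ form a smooth projective family over $\mathcal P$, and $\phi$ is an isomorphism of local systems.

\subsection{Moving the plane}

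\begin{lemma}\label{monodromy}
Let $X$ be general. Every $T_v$ is the monodromy of $H$ along some loop in $U(X)$.
\end{lemma}

\begin{proof}
We may assume that $v\notin2V$. By Proposition \ref{Collino}, there is a loop $\gamma$ in $U(X)$ with $\tau(\gamma)=v$. Its monodromy fixes $\beta$ and is trivial on $\overline H\simeq V$. So it has the form $x\mapsto x+\chi(\bar x)\beta$ for a homomorphism $\chi:V\to\ZZ/2$. It suffices to show that $\chi(\alpha)=0$ implies that $(\alpha,v)$ is even, for then $\chi=(\ \cdot\ ,v)\bmod 2$.

Let $p:F_\gamma\to Y_\gamma$ be the family of the conic bundles $F^\circ\to Y^\circ$ over the circle $\gamma$. The classes $z(\alpha)$ on the fibers are the restrictions of a class $z\in H^3(F_\gamma)$, defined by the same formula. Lift $\gamma$ to a loop $\gamma'$ in $Y_\gamma$. Then $p^{-1}(\gamma')$ is a 3-cycle, and the integral of $z$ over it is the integral of $\alpha$ over the 5-cycle swept out by the corresponding quadrics. Each quadric, together with its plane $\Pi$, is a section of $X$ by a $\PP^3$. The Grassmannian is simply connected, so these sections sweep out a cycle homologous to zero. Hence
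\begin{equation}\label{tube}
\int_{p^{-1}(\gamma')}z=\pm(\alpha,v).
\end{equation}

Suppose that $\chi(\alpha)=0$. Then a lifting of $\phi(\alpha)$ to $H\subset H^3(Y^\circ)$ is monodromy invariant. By the Wang sequence, it extends to a class $A\in H^3(Y_\gamma)$. The class $z-p^*A$ vanishes on the fiber $F^\circ$. By the Wang sequence again, it is the image of a class $w\in H^2(F^\circ)$. The integral (\ref{tube}) is then, up to sign, the degree of $w$ on a conic. This degree annihilates $\beta$ by the Gysin sequence, so it is even.
\end{proof}

\subsection{Acquiring a node}
By a \emph{nodal degeneration} we mean a projective family over a small disc $\Delta$ in an algebraic curve, with smooth total space, whose only singular fiber lies over $0$ and has one node. A cycle $Z$ of dimension $m+2$ on the product of smooth projective varieties $A$ and $B$, of dimensions $2m+1$ and 3, induces a map
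$$
Z_*:H^{2m+1}(A)\to H_3(B),\qquad x\mapsto\pr_{B*}([Z]\cap\pr_A^*x).
$$

\begin{lemma}\label{principle}
Let $\mathbf A,\mathbf B$ be nodal degenerations over $\Delta$ of relative dimensions $2m+1\geq 3$ and $3$, with vanishing cycles $\delta_A,\delta_B$. Let $Z$ be a cycle of dimension $m+2$ on $A_t\times B_t$ whose class stays algebraic under parallel transport in $\Delta\smallsetminus\{0\}$. Then $Z_*\delta_A\in\ZZ\delta_B$.
\end{lemma}

\begin{proof}
The relative Hilbert scheme has countably many components. Hence, after a finite base change, the class of $Z$ is represented by a family of cycles $Z_t$, which has a limit $Z_0$ on $A_0\times B_0$. The cycles $Z_t$ and $Z_0$ are homologous in $\mathbf A\times\mathbf B$.

The space $\mathbf A$ retracts onto $A_0$, and it is obtained up to homotopy by attaching a cell to $A_t$ along the vanishing sphere. As $(\delta_A,\delta_A)=0$, the cohomology class $\delta_A$ extends to a class $\delta_0\in H^{2m+1}(\mathbf A)=H^{2m+1}(A_0)$. Since $\delta_A$ vanishes outside the Milnor fiber, $\delta_0$ vanishes on the smooth locus of $A_0$. Let $\widetilde A_0$ be the blow-up of the node. The exceptional quadric has no odd cohomology, so $H^{2m+1}(\widetilde A_0)$ injects into the cohomology of the smooth locus. Thus $\delta_0$ vanishes on $\widetilde A_0$.

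Each component of $Z_0$ has a resolution whose map to $A_0$ is constant or lifts to $\widetilde A_0$. By the projection formula, $[Z_0]\cap\pr_A^*\delta_0=0$. It follows that $Z_*\delta_A$ lies in the kernel of $H_3(B_t)\to H_3(\mathbf B)$, which is $\ZZ\delta_B$.
\end{proof}

\begin{lemma}\label{node}
There is a nodal degeneration $\{X_t\}$ of cubics containing a fixed plane $\Pi$, with $(X_t,\Pi)\in\mathcal P$ for $t\neq0$, such that the associated threefolds $\tY_t$ extend to a nodal degeneration. The vanishing cycles satisfy $\bar\delta_Y=\pm\delta_X$.
\end{lemma}

\begin{proof}
Fix $e\in\PP^3$. Choose $a,b,c$ general under the conditions that the $b_i$ vanish at $e$ and that $c$ is singular at $e$. Such matrices generate $(\operatorname{Sym}^2E^\vee)(1)$ away from $e$, so $M$ is transversal to the rank loci there. The cubic is smooth along $\Pi$, since $a$ is general. Near $e$ the matrix $a$ is invertible, and the function $k=c-b^ta^{-1}b$ has a nondegenerate critical point at $e$, with value 0.

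Include $M$ in a general pencil $M_t$. Near the singular points over $e$, the cubics and the double solids have the local equations
$$
u_0^2+u_1^2+u_2^2+k_t(y)=0\qquad\text{and}\qquad w^2=k_t(y),
$$
with $\partial_tk_t(e)\neq0$. Blowing up the 31 nodes which persist in the pencil, we get two nodal degenerations. Their monodromies on $V\simeq\overline H$ coincide, so $\bar\delta_Y=\pm\delta_X$ by the Picard--Lefschetz formula.
\end{proof}

Transporting $\delta_Y$ along all paths in $\mathcal P$, we obtain a subset $D\subset H$. The map from $\mathcal P$ to the space of smooth cubics is dominant with connected general fiber, so it is surjective on fundamental groups. Hence the classes $\pm\bar\delta$, $\delta\in D$, are all the vanishing cycles of $X$. By the Lefschetz theory, they generate $V$. In particular, the elements of $D$ have infinite order.

\subsection{Stable birational types}

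\begin{theorem}\label{stable}
Let $(X,\Pi,\Pi')$ be very general, and put $\tY=\tY_\Pi$, $\tY'=\tY_{\Pi'}$. Then:

(i) For every cycle $Z$ of dimension $3$ on $\tY'\times\tY$, the map $Z_*:H^3(\tY')\to H^3(\tY)$ kills the torsion, and modulo torsion it is divisible by $2$.

(ii) $Y_\Pi$ and $Y_{\Pi'}$ are not stably birational.

(iii) No odd multiple of $\phi$ is induced by an algebraic cycle on $X\times\tY$. So the integral Hodge conjecture fails, even modulo torsion, on $X\times\tY$ and on $\tY'\times\tY$.
\end{theorem}

\begin{proof}
(i) The triple is very general, so by the countability and properness of the components of the relative Hilbert scheme, all parallel transports of the class of $Z$ over $\mathcal Q$ are algebraic. Transport it to a general point of the diagonal $\mathcal P$. Let $\mathcal A\subset\operatorname{End}H$ be the group of maps induced at this point by classes whose parallel transports over $\mathcal Q$ are all algebraic. We have to prove the assertion for every $f\in\mathcal A$.

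We can move the two planes independently. By Lemma \ref{monodromy}, $\mathcal A$ therefore contains the maps
$$
T_vf-f:\ x\mapsto(\overline{f(x)},v)\,\beta,\qquad fT_v-f:\ x\mapsto(\bar x,v)\,f(\beta)
$$
for all $v\in V$. By Lemmas \ref{principle} and \ref{node}, every element of $\mathcal A$ sends each $\delta\in D$ into the torsion free group $\ZZ\delta$. Our two maps have torsion values, so they vanish on $D$. Thus
$$
(\overline{f(\delta)},v)\in2\ZZ,\qquad(\bar\delta,v)f(\beta)=0\qquad(\delta\in D,\ v\in V).
$$
The lattice $V$ is unimodular and generated by the $\bar\delta$. So the first relation says that $f$ is divisible by 2 on $\overline H$, and the second that $f(\beta)=0$.

(ii) The graph of a birational map between $\tY\times\PP^n$ and $\tY'\times\PP^n$ induces an isomorphism of the groups $\Tors H^3$ \cite{AM}. Compose it with the pullback by $\tY'\times\PP^n\to\tY'$ and the restriction to $\tY\times\{\mathrm{point}\}$. The result is a cycle of dimension 3 on $\tY'\times\tY$ which does not kill the torsion. This contradicts (i).

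(iii) Let $f:V\to H$ be induced by a cycle on $X\times\tY$. As above, $T_vf-f$ is induced by a class which stays algebraic over $\mathcal P$. By Lemma \ref{principle} with $m=2$, it sends $\bar\delta$ into $\ZZ\delta$, hence to zero, for every $\delta\in D$. So $f$ is divisible by 2 modulo torsion. Finally, the Hodge isomorphisms given by Theorem \ref{iso} define integral Hodge classes on the two products, by the K\"unneth formula.
\end{proof}

The factor 2 in (iii) is optimal. By (\ref{phi}), the map $2\phi$ is $\alpha\mapsto p_*(\sigma z(\alpha))$, computed on a resolution of $F\dashrightarrow\tY$, and so it is algebraic.

\section{Parametrizations of $J(X)$}

\subsection{A cubic fivefold with 26 nodes}

\begin{lemma}\label{26}
There is a cubic fivefold $X_0$ whose singularities are $26$ nodes and which has the following property. Let $X_t$ be a nearby smooth cubic and $\Lambda\subset H_5(X_t)$ the subgroup generated by the $26$ vanishing cycles. Then there is a primitive class $\epsilon\in H_5(X_t)$ with $\epsilon\notin\Lambda$ and $2\epsilon\in\Lambda$.
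\end{lemma}

\begin{proof}
Start with the Segre cubic $X_*$, defined by $f=\sum_{i=1}^8x_i^3$ in the hyperplane $\sum x_i=0$ of $\PP^7$. For a subset $I\subset\{1,\dots,8\}$ with four elements, let $p_I$ be the vector with coordinates $1$ on $I$ and $-1$ elsewhere. We identify $I$ with its complement. The singularities of $X_*$ are the 35 nodes $p_I$.

Put $\ell=\sum_{i\in I}x_i$. The cubic form $\ell(\ell^2-4x_1^2)$ vanishes at all the nodes except $p_I$. So the nodes impose independent conditions on cubics, and any subset of them can be preserved while the others are smoothed. Let $\delta_I$ be the vanishing cycles on a nearby smooth cubic.

Let $Q$ be a quadratic form, $\Omega$ the standard 6-form of $\PP^6$, and $f_t$ a general smoothing of $f$. As $t\to0$, the period of the residue of $Q\Omega/f_t^3$ over $\delta_I$ tends to $\kappa\,Q(p_I)/\sqrt{d_I}$. Here $\kappa\neq0$ is a universal constant and $d_I$ is the discriminant of the Hessian of $f$ at $p_I$. This is the usual local computation at a node, compare \cite{C}, \cite{S}. By symmetry, $d_I$ does not depend on $I$. So the $\delta_I$ can be oriented in such a way that
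\begin{equation}\label{quadrics}
\sum r_I\delta_I=0\quad\Longrightarrow\quad\sum r_IQ(p_I)=0\ \text{ for all }Q.
\end{equation}

There are 20 nodes with $x_1=-x_2$. Let $\Lambda_0$ be generated by their vanishing cycles. The other 15 nodes correspond to the sets $\{1,2,i,j\}$ with distinct $i,j\in\{3,\dots,8\}$, and for them we write $\delta_{ij}$, $r_{ij}$. The form $Q=(x_1+x_2)(x_1+x_i)$ equals 4 at the nodes with $x_1=x_2=x_i$ and vanishes at the others. By (\ref{quadrics}), every relation between the $\delta_I$ satisfies
\begin{equation}\label{vertex}
\sum_{j\ne i}r_{ij}=0\qquad(i=3,\dots,8).
\end{equation}

Now let $\{i,j,k,l,m,n\}=\{3,\dots,8\}$. The 3-space
$$
x_1+x_m=x_2+x_n=x_i+x_j=x_k+x_l=0
$$
lies in $X_*$ and passes through eight nodes. At each of them, its link is homologous in the Milnor fiber to the vanishing sphere, up to sign. We get a relation with eight coefficients $\pm1$. Modulo $\Lambda_0$ it involves only $\delta_{ik},\delta_{il},\delta_{jk},\delta_{jl}$, and (\ref{vertex}) determines the signs:
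$$
\delta_{ik}+\delta_{jl}\equiv\delta_{il}+\delta_{jk}\pmod{\Lambda_0}.
$$
In particular,
$$
\delta_{36}+\delta_{47}\equiv\delta_{34}+\delta_{67},\quad
\delta_{36}+\delta_{58}\equiv\delta_{35}+\delta_{68},\quad
\delta_{47}+\delta_{58}\equiv\delta_{45}+\delta_{78},
$$
and therefore
$$
2\delta_{36}\equiv\delta_{34}+\delta_{35}-\delta_{45}+\delta_{67}+\delta_{68}-\delta_{78}\pmod{\Lambda_0}.
$$

Let $X_0$ be a small deformation of $X_*$ which preserves exactly the 20 nodes of $\Lambda_0$ and the six nodes on the right hand side. Put $\epsilon=\delta_{36}$. Then $2\epsilon\in\Lambda$. The class $\epsilon$ is primitive, because the vanishing cycles of a cubic are conjugate and generate its middle homology. If $\epsilon$ were in $\Lambda$, there would be a relation with $r_{36}=1$ and $r_{ij}=0$ for all the other pairs with $i\le5<j$. Adding the equations (\ref{vertex}) for $i=3,4,5$, we would get $2(r_{34}+r_{35}+r_{45})+1=0$.
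\end{proof}

\subsection{Curves in $J(X)$ which carry no family of cycles}
Let $\mathbf X=\{X_t\}$ be a general pencil of cubics through $X_0$. We regard it as a family over an open neighborhood $C$ of $0$ in $\PP^1$ with no other singular fiber.

\begin{proposition}\label{curve}
For very general $t\in C$, there is a smooth curve $D_t\subset J(X_t)$ such that no codimension $3$ cycle on $D_t\times X_t$ induces an odd multiple of the natural map $H_1(D_t)\to H_1(J(X_t))=H_5(X_t)$.
\end{proposition}

\begin{proof}
The $J(X_t)$ extend to a semi-abelian scheme $\mathbf J\to C$. The lattice of one-parameter subgroups of $J_0$ is the saturation in $H_5(X_t)$ of the image of the logarithm of the monodromy. By the Picard--Lefschetz formula, this is the saturation of $\Lambda$. Hence $\epsilon$ defines a subgroup $G\simeq\CC^*$ of $J_0$.

Embed $\mathbf J$ in a projective space and cut it by 20 general hypersurfaces of large degree containing $G$. We get a surface $\mathbf D\to C$ whose general fiber is a smooth curve $D_t\subset J(X_t)$. At the generic point of $G$, the map $\mathbf D\to C$ is smooth and its fiber is $G$.

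Suppose that for uncountably many $t$ there is a cycle on $D_t\times X_t$ which induces an odd multiple of the natural map. Then, after a finite base change, there are an odd integer $d$ and a cycle $\mathbf Z$ on $\mathbf D\times_C\mathbf X$ which induces $d$ times the natural map on the general fiber. The surface $\mathbf D$ is still smooth over the base at the generic point of $G$. We discard the components of $\mathbf Z$ that do not dominate $\mathbf D$, as they act by zero on $H_1(D_t)$. The remaining components are flat over a neighborhood of the generic point of $G$.

Choose a circle $\gamma_0=\{|z|=\mathrm{const}\}\subset G$ along which this smoothness and flatness hold. It deforms to loops $\gamma_t\subset D_t$ of class $\epsilon$. The 2-cycles parametrized by $\gamma_t$ sweep out a 5-cycle of class $d\epsilon$ in $X_t$. Its specialization in $H_5(X_0)$ is swept out by the 2-cycles parametrized by $\gamma_0$. By the properness of the Hilbert scheme of $X_0$, the latter belong to a family over the compactification $\PP^1$ of $G$, and $\gamma_0$ bounds a disc in $\PP^1$. So $d\epsilon$ lies in the kernel of $H_5(X_t)\to H_5(X_0)$, which is $\Lambda$. As $d$ is odd, this contradicts Lemma \ref{26}.
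\end{proof}

\begin{theorem}\label{param}
Let $X$ be a very general cubic fivefold, $B$ a smooth connected projective variety, and $Z$ a codimension $3$ cycle on $B\times X$ whose Abel--Jacobi map $\Phi:B\to J(X)$ is dominant. Then the general fiber of $\Phi$ is not rationally connected. If $\Phi$ is generically finite, its degree is even. In particular, there is no universal codimension $3$ cycle on $J(X)\times X$.
\end{theorem}

\begin{proof}
The cubics for which the conclusion fails form a countable union of constructible sets. Suppose that one of these sets is dense. Then it contains almost all members of a general pencil through $X_0$. So the conclusion fails for a cubic $X=X_t$ whose intermediate Jacobian contains a curve $D=D_t$ as in Proposition \ref{curve}.

Recall that $\Phi_*:H_1(B)\to H_1(J(X))=H_5(X)$ is the map induced by $Z$. Translating $D$ does not change the natural map $H_1(D)\to H_5(X)$, so we may assume that $D$ passes through a general point of $J(X)$.

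If the general fiber of $\Phi$ is rationally connected, then $D$ lifts to $B$, because a rationally connected fibration over a curve has a section \cite{GHS}. The pullback of $Z$ to $D\times X$ then induces the natural map. If $\Phi$ is generically finite of odd degree $d$, then the restriction of $(\Phi\times\mathrm{id})_*Z$ to $D\times X$ induces $d$ times the natural map. Both cases contradict the choice of $D$.
\end{proof}

\end{document}
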